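# Power-law relaxation of the kinetic Ashkin–Teller model on the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath dynamics of the critical Ashkin–Teller model at every point between the four-state Potts model and the decoupled Ising model. We prove that the relaxation time is at most a power of the lattice size, so that the dynamic exponent $z$ is finite. The magnetic and electric order decay at least as a power of time from any translation-invariant initial state, ordered or disordered. Their equilibrium autocorrelations lie between two powers of time. We also prove that the pair of initial-slip exponents, if it exists, cannot be constant along the line.

---

A system quenched to its critical point is expected to obey scaling laws long before it reaches equilibrium [1,2]. Li, Liu, Schülke and Zheng [3] tested this for the Ashkin–Teller model, whose static exponents change along a line of critical points [4]. Their simulations gave power laws for both order parameters, initial-slip exponents $\theta_m,\theta_e$ that depend on the coupling, and values of $z$ between 2.1 and 2.4. Later simulations by Fernandes et al. [5] support this picture.

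Much less has been proved. Lubetzky and Sly [6] bounded the relaxation time on an $L\times L$ lattice by a power of $L$ at the Ising point. Gheissari and Lubetzky [7] obtained $L^{C\log L}$ at the four-state Potts point. Masaoka, Soejima and Watanabe [8] established the lower bound $z\ge2$. We know of no subexponential upper bound between the two special points. There the dynamics is not monotone, and the cluster representation has two interacting layers, so a crossing in one layer does not screen the other.

Our main results, Theorems 2 and 3, give power-law bounds on this whole segment. Like [6], we reduce the length scale by a fixed factor at a bounded cost. The new step is to build suitable boundary conditions by local moves, so that no screening estimate is needed along an arbitrary boundary.

Each site of the $L\times L$ torus carries a *colour* $(\sigma_i,\tau_i)\in\{\pm1\}^2$. We write $\psi_i=\sigma_i\tau_i$. The Gibbs measure is

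$$\mu\propto\exp\sum_{\langle ij\rangle}\big[K(\sigma_i\sigma_j+\tau_i\tau_j)+K_4\psi_i\psi_j\big].\tag{1}$$

Throughout we assume

$$e^{-2K_4}=\sinh 2K,\qquad 0\le K_4\le K.\tag{2}$$

With the parameter $y$ defined by $2\cos(\pi y/2)=e^{4K_4}-1$, this is the segment $0\le y\le1$. It contains seven of the eight couplings simulated in [3]. The Potts point is $y=0$ and the decoupling point is $y=1$. The letters $c,C,a,b,\alpha,\kappa$ denote positive constants that depend only on $y$.

Every site has a Poisson clock of rate one. When it rings, the colour of the site is redrawn from its conditional Gibbs law. For a set $B$ of sites put

$$Q_Bf=f-\mu(f\mid\text{spins outside }B).$$

The generator is $\mathcal L=-\sum_iQ_i$, and the Dirichlet form is $\mathcal E(f)=\sum_i\|Q_if\|^2$, with the norm of $L^2(\mu)$. The relaxation time $t_{\rm rel}$ is the inverse spectral gap. The magnetic order $M(t)$ and the electric order $E(t)$ are the expectations of $\sigma_0(t)$ and $\psi_0(t)$. Distances are taken in the maximum norm, $\Lambda_n(x)$ is the box of radius $n$ about $x$, and $\Lambda_n=\Lambda_n(0)$. Rounding to integers is suppressed.

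We begin with disordered initial states. Let the initial colours be independent, with probabilities $(1+m_0\sigma)/4$ or $(1+e_0\psi)/4$. The corresponding linear responses at $m_0=e_0=0$ are [9]

$$\chi_m(t)=\frac{\partial M}{\partial m_0}=\sum_j\langle\sigma_j(0)\sigma_0(t)\rangle,\qquad\chi_e(t)=\frac{\partial E}{\partial e_0}=\sum_j\langle\psi_j(0)\psi_0(t)\rangle.\tag{3}$$

Scaling predicts $\chi_m\sim t^{\theta_m}$ and $\chi_e\sim t^{\theta_e}$ for $L\to\infty$.

**Theorem 1.** *At $y=0$ one has $\chi_e=\chi_m$. At $y=1$, for $1\le t\le L/5$,*

$$0\le\chi_e(t)\le Ct^{-a}\min\{1,\chi_m(t)\}+Ce^{-t^a}.\tag{4}$$

Thus, if the exponents exist, $\theta_e=\theta_m$ at $y=0$, whereas $\theta_e<\min\{0,\theta_m\}$ at $y=1$. They cannot both be constant.

*Proof.* At $y=0$ the map $(\sigma,\tau)\mapsto(\psi,\tau)$ preserves the dynamics and exchanges the two orders, as noted in [3].

At $y=1$, condition on the ringing times. Then $\sigma$ and $\tau$ evolve independently, by the same monotone Ising dynamics. The conditional mean $F$ of $\sigma_0(t)$ is an odd increasing function of $\sigma(0)$. Let $u$ be its maximum, and let $g_j$ be the average of $\sigma_j(0)F$ over uniform initial spins. Then $0\le g_j\le u$, and Bessel's inequality gives $\sum_jg_j^2\le u^2\le1$. Averaging over the ringing times,

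$$\chi_m=\mathbb E\sum_jg_j,\qquad\chi_e=\mathbb E\sum_jg_j^2.$$

Freezing the spins outside $\Lambda_\ell$ to $+1$ increases $u$ to a value $u_\ell$. By monotonicity $u_\ell\ge m_\ell$, the equilibrium magnetization at the centre of this box. By (8) below, $m_\ell\le C\ell^{-\alpha}$.

The inverse gap in the box is at most $C\ell^{\kappa_0}$ for some $\kappa_0$ [6]. Hence $\mathbb Eu_\ell-m_\ell\le\exp(C\ell^2-ct\ell^{-\kappa_0})$. Take $\ell=t^{1/(\kappa_0+3)}$ and apply Markov's inequality to $u_\ell-m_\ell$. This gives $u\le Ct^{-a}$ outside an event of probability $Ce^{-t^a}$. Since $\sum g_j^2\le u\min\{1,\sum g_j\}$, (4) follows. ∎

We next consider the exponent $z$. The following statements hold at every point of the segment (2).

**Theorem 2.** *The relaxation time satisfies $t_{\rm rel}\le CL^\kappa$. Moreover, for $L>10n+1$ and every function $f$ of the spins,*

$$\|Q_{\Lambda_n}f\|^2\le Cn^\kappa\sum_{i\in\Lambda_{5n}}\|Q_if\|^2.\tag{5}$$

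**Theorem 3.** *For every translation-invariant initial law, every $L$ and all $t\ge1$,*

$$|M(t)|+|E(t)|\le Ct^{-a}.\tag{6}$$

*The equilibrium autocorrelations $A(t)=\mu(f\,e^{t\mathcal L}f)$, with $f=\sigma_0$ or $f=\psi_0$, satisfy*

$$ct^{-b}\le A(t)\le Ct^{-a}\qquad(1\le t\le cL).\tag{7}$$

In particular, the exponents $z_m,z_e$ defined in [3] by the decay from the ordered state are finite whenever they exist.

The proofs use the two-layer random-cluster representation of Pfister and Velenik [10]. Up to a common factor, a bond has weight $1$, $v=e^{-2K-2K_4}$ or $w=e^{-4K}$, according as none, one or both of $\sigma,\tau$ differ across it. Condition (2) reads

$$2v+w=1,\qquad v^2\le w\le v.$$

The bond weight therefore equals $w+(v-w)(\delta_\sigma+\delta_\tau)+2w\,\delta_\sigma\delta_\tau$, where $\delta$ indicates agreement.

On expanding, each bond becomes open or closed in a $\sigma$-layer and in a $\tau$-layer. Its weight is $w$, $v-w$ or $2w$ if it is open in none, one or both. Every cluster of either layer has weight 2. We call this bond measure $\phi$. Independent fair signs on the clusters reproduce $\mu$, and $\mathbb P$ denotes the joint law of spins and bonds. Three standard properties will be used.

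1. **Monotonicity.** Since $2w^2\ge(v-w)^2$, the FKG lattice condition holds. Given the bonds outside a region, those inside have a law of the same form with a *wiring*, that is, a partition of the boundary sites in each layer. This law increases with the wiring and with any fixed bonds. We write $\phi^1$ for the fully wired measure.
2. **Self-duality.** Declare a dual bond open when its primal bond is closed. By Euler's formula, the dual configuration in a planar region has the same weights.
3. **Fixed spins.** Given the spins outside a region, its bonds have law $\phi^1(\cdot\mid D)$. Here $D$ is the decreasing event that neither layer connects boundary sites with different spins in that layer.

We also need a second representation, due to Glazman and Peled and to Lis [11]. Each bond whose ends have the same colour is independently declared a *link* with probability $1-w$. A link is *positive* if $\psi=+1$ on it. Given $\psi$, the links form the FK configuration of the Ising spins $\sigma$ on the two sets $U^\pm=\{\psi=\pm1\}$. Given $\psi$ and the links, each cluster of links without a pinned site carries an independent fair sign $\sigma$.

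The one deep equilibrium input is a theorem of Duminil-Copin, Karrila, Manolescu and Oulamara [12, Theorem 1.4]. It concerns the six-vertex height function $h$ with weights $1,1,\mathbf c$, where $1\le\mathbf c\le2$. Fix $k$ and a bound on the absolute boundary heights. Then, uniformly in large $n$ and in domains containing the square of radius $2n$, there is probability at least $c$ that this square contains a circuit of adjacent faces with $h\ge k$ surrounding the square of radius $n$.

**Lemma 1.** *Consider the model on a finite graph, with a set $H^+$ of sites pinned to $(+,+)$ and a set $H^-$ pinned to $(-,+)$. Suppose the graph contains $m$ lattice boxes $\Lambda_{8\ell}(x_i)$, with $\ell$ large. Suppose each avoids $H^-$ and is attached to the rest of the graph only at its boundary. With probability at least $c^m$, every box contains a circuit of positive links surrounding $\Lambda_\ell(x_i)$.*

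*Proof.* First take one box with its boundary pinned to $(+,+)$. Put spins on the plaquettes, uniformly among the assignments that change only across links. By Euler's formula the number of assignments is proportional to $2^{k+n}$, where $k$ counts clusters of links and $n$ counts links.

Sum over $\sigma$ and over the links, using $(1-w)/2=v$. A bond then has weight $v+w$ if both $\psi$ and the plaquette spins agree at it, weight $v$ if exactly one pair agrees, and weight zero otherwise. This is the six-vertex model with $\mathbf c=1+w/v\in(1,2]$. Its height is even on sites, odd on plaquettes and zero on the boundary, and $\psi=+1$ means $h\equiv0\pmod4$.

By [12], with probability at least $c$ a circuit with $h\ge4$ surrounds $\Lambda_\ell$. All plaquettes at its sites have $h\ge3$. The outer boundary of their component in $\{h\ge3\}$ separates plaquettes of heights 3 and 1. It is therefore a circuit of links with $h=2$, that is, with $\psi=-1$. Reversing $\sigma$ proves the claim for one box with boundary colour $(-,+)$.

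The general case follows from a monotonicity found in [11,13], which we recall. The weight of $\psi$ is proportional to $Z(U^+)Z(U^-)$, where

$$Z(U)=\sum_\sigma\prod_{\langle ij\rangle\subset U}(\mathbf c+\sigma_i\sigma_j)$$

and the sum respects the pinned spins. Since $\mathbf c\ge1$, Griffiths' inequalities show that $Z(U\cup\{i\})/Z(U)$ increases with $U$. So $\psi$ satisfies the FKG condition. Given $\psi$, the positive links are positively associated, and their law increases with $\psi$. The $m$ circuit events are therefore positively correlated.

Again by Griffiths' inequalities, pinning sites to $(+,+)$ multiplies the weight of $\psi$ by an increasing function. It also wires positive links. Pinning sites to $(-,+)$ multiplies the weight by a decreasing function and leaves the positive links unchanged given $\psi$. So the probability for one box can only decrease if we release $H^+$ and pin the boundary of the box to $(-,+)$. This is the case already treated. ∎

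If the small boxes cover a connected set, the outer boundary of the union of the enclosed regions is a single circuit of positive links around that set. It has colour $(+,+)$ with conditional probability at least $1/2$.

A *frame* is the set of points outside a rectangle and within distance $d$ of it. All frames below have $d$ large and diameter at most $10^4d$. A bond belongs to a region if its midpoint does.

**Lemma 2.** *For any wiring, with probability at least $c$ neither layer has an open path across a given frame. Equivalently, each layer has an open dual circuit in it.*

*Proof.* It suffices to treat $\phi^1$. Contract the inner and outer boundaries to two separate sites $i,j$. This changes probabilities by at most a factor 4. The probability of a crossing in the $\sigma$-layer now equals $\langle\sigma_i\sigma_j\rangle$, which is also the probability that links join $i$ to $j$.

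By symmetry we may pin $j$ to $(-,+)$. With probability at least $c$, Lemma 1 gives a circuit of positive links, which a path of links from $j$ cannot cross. The same holds for the $\tau$-layer, and FKG combines the two. ∎

Applying this in dyadic frames, with properties 1 and 3, bounds the probability that the $\sigma$-cluster of the origin leaves $\Lambda_n$. For all spins outside $\Lambda_n$ we obtain

$$|\mu(\sigma_0\mid\text{outside})|+|\mu(\psi_0\mid\text{outside})|\le Cn^{-\alpha}.\tag{8}$$

**Lemma 3.** *Identify an arbitrary set $H$ of sites of a frame with a single ghost site. Attach a finite graph, with any wirings in the two layers, to the inner boundary and the ghost. Impose a wiring $\zeta$ on the outer boundary and the ghost. When $\zeta$ is changed, the probability of each configuration of the attached bonds changes by at most a factor $C$.*

*Proof.* A configuration of the attached bonds induces a wiring $\xi$ of the inner boundary and the ghost. Its weight depends on $\zeta$ only through the partition function $Z(\xi,\zeta)$ of the frame. Write 0 for the free wiring and 1 for the wiring of the whole boundary component to the ghost in both layers.

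For $\xi'\ge\xi$, the ratio $Z(\xi',\zeta)/Z(\xi,\zeta)$ is the expectation of $2^{-N}$, where $N$ counts the additional mergers of clusters. This function increases with the bonds and with $\zeta$, so by property 1 the ratio increases with $\zeta$. Consequently

$$1\le\frac{Z(\xi,\zeta)Z(0,0)}{Z(\xi,0)Z(0,\zeta)}\le\frac{Z(1,1)Z(0,0)}{Z(1,0)Z(0,1)}=\frac{P(I\mid O)}{P(I)}.\tag{9}$$

Here $P$ is the spin measure on the frame with $H$ pinned to $(+,+)$. The events $I$ and $O$ say that the inner and the outer boundary, respectively, have this colour.

By Lemma 1, a circuit of colour $(+,+)$ separates the boundaries with probability at least $c$. Condition on the outermost such circuit $\gamma$. The Markov property and Griffiths' inequalities give

$$P(I\mid\gamma)=P\big(I\mid\gamma\text{ has colour }(+,+),\,O\big)\ge P(I\mid O).$$

Hence $P(I)\ge cP(I\mid O)$, and the right side of (9) is bounded. ∎

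We now describe the local moves. A *move in a box $B$* is a Markov kernel $T'$ on spins and bonds such that $T'\le CT$ on the states to which it is applied. Here $T$ must preserve $\mathbb P$ and change no spin outside $B$.

Start with $\eta_0\sim\mathbb P$ and apply a bounded number of moves, in boxes $B_1,\dots,B_m$. The law after $j$ moves is at most $C^j\mathbb P$. The change of $f$ in move $j$ equals the change of $Q_{B_j}f$. Cauchy–Schwarz therefore gives

$$\mathbb E\big[f(\eta_0)-f(\eta_m)\big]^2\le C\sum_{j=1}^m\|Q_{B_j}f\|^2.\tag{10}$$

Our aim is to erase the initial spins in a large region by moves in much smaller boxes.

Let $r$ be large and $\epsilon=r/100$. Cut the lattice by horizontal and vertical lines into rectangular *cells* with sides between $100r$ and $200r$. We use the following geometry.

- The *patch* and the *core* of a cell consist of its points at distance at least $r$ and $3r$, respectively, from its boundary.
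- The midpoint of a cell side is a *gate*. Near a gate we use coordinates $(X,Y)$ centred at it, with the side along $X=0$.
- Each gate has four *segments*, given by $X=\pm3r$, $5r\le|Y|\le9r$. Thus each core has eight.
- The *zone* of a segment is its $1.6r$-neighbourhood. The zones are disjoint and lie in the patches.

Fix a grid $\mathcal X$ of sites with spacing between $\epsilon/2$ and $\epsilon$. Let $C_x$ be the decreasing event that each layer has an open dual circuit in $\Lambda_{2\epsilon}(x)$ surrounding $\Lambda_\epsilon(x)$. A curve is *lined* if $C_x$ holds for all $x\in\mathcal X$ within $\epsilon$ of it. In each layer, a lined curve is surrounded by an open dual circuit within distance $3\epsilon$. The clusters meeting the curve then stay within that distance.

By Lemma 2, $\phi^1_{\Lambda_{2\epsilon}(x)}(C_x)\ge2c_1$ for some $c_1>0$. Define

$$p_x=\phi^1_{\Lambda_{2\epsilon}(x)}(C_x\mid\text{the core bonds in this box}).$$

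This is a decreasing function of those bonds, and $p_x\ge c_1$ has $\phi^1$-probability at least $c_1$. For a box inside a core, $p_x$ is the indicator of $C_x$. For a box meeting no core, $p_x\ge2c_1$.

Take any of our random-cluster measures on a region containing the boxes, conditioned on the core bonds and possibly on a decreasing event. By property 1, the conditional probabilities satisfy

$$\Pr\Big(\bigcap_xC_x\Big)\ge\prod_xp_x.\tag{11}$$

To use Lemma 3 we need pinned sets for the *dual* model. Give each dual cluster of either layer an independent fair sign, which colours the dual sites. Consider the dual circuits of colour $(+,+)$ that surround the $r/4$-neighbourhood of a segment and lie in its $r/2$-neighbourhood. The *anchor* of the segment, if there is such a circuit, is the innermost one together with the colours on and inside it.

Whether a given circuit is innermost depends only on those colours. Given the bonds, a specified compatible anchor therefore has probability $q=2^{-N}$. Here $N$ counts the dual clusters of both layers that meet the circuit or its interior.

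An anchor is *admissible* if $C_x$ holds for all $x\in\mathcal X$ within $3r/2$ of its segment, once the dual bonds on and inside its circuit are declared open. Each layer then has an actual open dual circuit around the anchor within the zone. So $q$ is determined by the bonds of the zone. For several admissible anchors, the joint probability is at least the product of their $q$'s, because a cluster shared by two of them has sign $+$ in both.

A patch is *good* if two conditions hold:

- $p_x\ge c_1$ for every $x\in\mathcal X$ whose box meets its core and which is farther than $r$ from all segments;
- in each of its eight zones, the sum of $q$ over admissible anchors is at least $c_2$.

**Lemma 4.** *For a suitable $c_2>0$, the patch is good with probability at least $c$ under the wired measure $\phi^1_{\rm cell}$. For any spins on the boundary of the cell, the law of the patch bonds is at least $c$ times their law under $\phi^1_{\rm cell}$.*

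*Proof.* Under $\phi^1_{\rm cell}$ the dual colours form an Ashkin–Teller model with the couplings (2) and free boundary. By Lemma 1, all eight anchors exist with probability at least $c$.

Condition on them and on the bonds on and inside their circuits. The remaining dual bonds have the random-cluster law with these circuits wired together. Admissibility and the first condition for goodness consist of boundedly many decreasing events. Each has probability at least $c_1$, by comparison with $\phi^1$ in its box. By FKG they hold together with probability at least $c$.

So, with probability at least $c$, the bonds are such that this whole event has conditional probability at least a constant $c_2$ over the colouring. Such bonds give a good patch.

For the second claim, split the margin between the patch and the cell boundary into two frames of width $r/2$. By property 3, FKG and Lemma 2, with probability at least $c$ no open path crosses the outer frame. On this event $D$ depends only on the bonds of that frame. Conditioning on them leaves a random-cluster measure with some wiring. Lemma 3, applied to the inner frame with $H$ empty, completes the proof. ∎

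*Proof of Theorem 2.* We perform five rounds of moves.

**Round 1: patches.** In each cell, draw the patch bonds from $\phi^1_{\rm cell}(\cdot\mid\text{good})$, independently of everything else. Draw the other variables in the interior of the cell from their conditional law under $\mathbb P$. By Lemma 4 this is a move, with $T$ the Gibbs resampling of the cell.

**Round 2: collars.** Around each gate, let $T$ resample the spins and the non-core bonds in the frame $\Lambda_{14r}\setminus\Lambda_{11r}$, given everything else. Let $T'$ be $T$ conditioned on the event that $\partial\Lambda_{12.5r}$ is lined. This event has probability at least $c$, by goodness, property 3 and (11). Afterwards each layer has an open dual circuit, its *collar*, in the frame. The bonds of cores and zones have not changed.

**Round 3: gates.** At each gate let $R=\{|X|<3r,\ |Y|<10r\}$. The kernel $T$ acts only when both collars are present, which does not depend on the bonds of $R$. It first colours the dual clusters. If all four anchors exist, it redraws the bonds of $R$ outside them, from their conditional law given the anchors and all other bonds. It then gives fresh signs to the primal clusters that meet $R$.

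This kernel preserves $\mathbb P$. Because of the collars, it reads and changes only variables in $\Lambda_{14r}$, and planar duality applies. The factor $2^{-N}$ cancels the weights of the dual clusters that meet the anchors. Thus the redrawn dual bonds have the random-cluster law with the four anchor circuits wired to a ghost.

Suppose the anchors are admissible. We apply Lemma 3 to the dual bonds in $\Lambda_{8r}\setminus\Lambda_{6r}$, with $H$ the set of dual sites in anchors or cores. The anchors cover the sides of $R$ across this frame. So the redrawn bonds of the frame meet fixed bonds only at the ghost.

We must also check that fixed bonds create no other connection between the inner and outer parts. Consider the polygon through

$$(3.1r,7r),\quad(7r,7r),\quad(7r,-7r),\quad(3.1r,-7r).$$

By goodness and admissibility, it is lined once the anchors are declared open. Each layer therefore has an open dual path in the core joining the two anchors on the right. The same holds on the left. Any fixed dual path from the inner to the outer part meets one of these paths or an anchor, and so is already wired to the ghost. For the same reason, the inner wiring is determined by the anchors and the patch bonds.

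Call the redrawn bonds with $|Y|<6r$ *inner*. By Lemma 3 their law is at least $c\rho$, where $\rho$ is their law for the free outer wiring. The measure $\rho$ depends only on the anchors and the patch bonds. By (11), it gives probability at least $c$ to the event that the axis $\{Y=0,\ |X|\le4r\}$ is lined.

Now define $T'$ in three steps:

1. Draw four admissible anchors independently, with probabilities proportional to $q$.
2. Draw the inner bonds from $\rho$, conditioned on the axis being lined.
3. Given these choices, draw the remaining bonds and signs as $T$ does.

Goodness and the preceding bounds give $T'\le CT$.

**Round 4: signs.** Let $\mathcal Y$ be the lattice grid that joins the centres of adjacent cells through the gates. It is now lined: in the cores by goodness, and across the gates by round 3. For each edge of $\mathcal Y$, give fresh signs to the clusters that meet it. This is a move, with $T$ doing so whenever these clusters stay within $3\epsilon$ of the edge.

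**Round 5: faces.** Resample the interior of each face of $\mathcal Y$, given the spins on its boundary.

Run these rounds from two initial states with the same random choices. The patch bonds coincide after round 1. Hence the anchors and inner bonds coincide in round 3, and so do all bonds within $3\epsilon$ of $\mathcal Y$. The spins on $\mathcal Y$ then coincide after round 4, and those in all faces after round 5.

For the local estimate take $r=n/10^4$, use cells of side $100r$, and treat only the cells contained in $\Lambda_{2n}$ and the gates between them. Every move reads and changes only variables in a box of radius $101r$. Within each of the first three rounds, no move reads a variable changed by another. Round 4 assigns the same signs in both runs. Two runs that start from the same spins outside $\Lambda_n$ therefore agree outside $\Lambda_{n+1000r}$ after round 4. The faces cover this box, so the final spins agree everywhere.

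It follows that $g=\mathbb E[f(\eta_m)\mid\text{initial spins}]$ depends only on the spins outside $\Lambda_n$. Hence $\|Q_{\Lambda_n}f\|\le\|f-g\|$. By Jensen's inequality and (10), for $n\ge n_0$,

$$\|Q_{\Lambda_n}f\|^2\le C\sum_{j=1}^m\|Q_{\Lambda_{n/2}(x_j)}f\|^2,\qquad x_j\in\Lambda_{2n},\tag{12}$$

where $C$ and $m$ do not depend on $n$.

Iterate (12) at most $\log_2n$ times. All boxes remain in $\Lambda_{5n}$. Boxes of radius below $n_0$ satisfy a Poincaré inequality with a bounded constant, uniformly in the boundary spins. This proves (5).

Finally take $r=L/10^5$ and treat the whole torus. The final spins are now independent of the initial ones. So (10) bounds $\operatorname{Var}_\mu f$ by a bounded sum of terms $C\|Q_{\Lambda_{L/20}(x_j)}f\|^2$. By (5), $\operatorname{Var}_\mu f\le CL^\kappa\mathcal E(f)$. ∎

To pass from (5) to decay in time we use the free-energy method of Holley [14]. Hu [15] used entropy estimates for the same purpose for the Ising autocorrelation. We may assume $\kappa\ge1$.

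*Proof of Theorem 3.* For $t\ge L^{\kappa+3}$, Theorem 2 bounds the total variation distance to $\mu$ by $\exp(CL^2-ctL^{-\kappa})$, which gives (6). Otherwise put

$$n=\min\{t^{1/(\kappa+3)},\sqrt L\}\ge t^{1/(2\kappa+6)}.$$

We may suppose that $n$ is large.

Let $f_s$ be the density of the law at time $s$ with respect to $\mu$, and put

$$S(s)=L^{-2}\mu(f_s\log f_s),\qquad J(s)=\|Q_0\sqrt{f_s}\|^2.$$

Then $S(0)\le C$. The entropy production inequality and translation invariance give $S'\le-4J$.

Pack the torus with non-adjacent boxes $B$ of radius $n$, leaving a set $W$ of at most $CL^2/n$ sites. Given the spins in $W$, the measure $\mu$ is a product over the boxes. The marginal on $W$ contributes at most $C|W|$ to the relative entropy. By tensorization, the remainder is at most the sum of the conditional entropies $\mu(\operatorname{Ent}_Bf_s)$.

Every configuration in a box has conditional probability at least $e^{-Cn^2}$. Therefore $\mu(\operatorname{Ent}_Bf_s)\le Cn^2\|Q_B\sqrt{f_s}\|^2$, by [16, Theorem A.1]. With (5) and translation invariance,

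$$S\le C/n+Cn^{\kappa+2}J.$$

Combining this with $S'\le-4J$ and $t\ge n^{\kappa+3}$, we find $S(t)\le C/n$.

Now pack the torus with boxes of radius $k=n^{1/4}$, leaving a set $W'$. Relative entropy with respect to a product measure is superadditive. So in some box the mean relative entropy of the conditional law given $W'$ is at most $Ck^2S(t)\le Cn^{-1/2}$. Pinsker's inequality, (8) and translation invariance give

$$|M(t)|+|E(t)|\le Cn^{-1/4}+Ck^{-\alpha}.$$

This proves (6).

For (7), let $g=e^{t\mathcal L}f$. The spectral theorem gives $\|g\|\le1$ and $\mathcal E(g)\le1/t$. By (5) and (8),

$$A(t)\le\|Q_{\Lambda_n}g\|+\|\mu(f\mid\text{spins outside }\Lambda_n)\|\le C(n^\kappa/t)^{1/2}+Cn^{-\alpha}.$$

The choice $n=t^{1/(2\kappa)}$ gives the upper bound.

For the lower bound, let $f'$ be the translate of $f$ to a site $j$ at distance $Ct$, with $C$ large. Except with probability $Ce^{-t}$, the updates that influence the two sites up to time $t$ lie in disjoint boxes. Given the initial state, the two variables at time $t$ thus have covariance at most $Ce^{-t}$. By stationarity,

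$$A(2t)=\|e^{t\mathcal L}f\|^2\ge\mu\big(e^{t\mathcal L}f\cdot e^{t\mathcal L}f'\big)\ge\mu(ff')-Ce^{-t}.$$

The correlation $\mu(ff')$ is at least the probability that $0$ and $j$ are connected in both layers. By duality, Lemma 2 also gives open primal circuits in both layers with probability at least $c$. A chain of $O(\log t)$ intersecting circuits, with boundedly many open bonds at its ends, joins the two sites. FKG gives $\mu(ff')\ge ct^{-b}$. This proves the lower bound for large $t$, and the remaining times follow because $A$ is decreasing. ∎

In summary, critical slowing down in the kinetic Ashkin–Teller model is at most algebraic for all $0\le y\le1$. This extends the Ising bound of [6] to the interacting models and removes the logarithm from the exponent in the Potts bound of [7] on the torus. The power-law relaxation seen in [3] is established as an upper bound for both order parameters and as a two-sided bound for their equilibrium autocorrelations.

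Several questions remain open. Our exponents are far from the measured ones. We have not proved that $z$, $\theta_m$ and $\theta_e$ exist as exact limits, nor that they vary continuously. The results concern Poisson updating, not a fixed order of sweeps. Finally, the part $1<y<4/3$ of the line is not covered: there $K_4<0$, and the positive association of the two layers, used in every round of the construction, is lost.
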